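\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Si}{\operatorname{Si}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.}\ }
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{center}
{\LARGE\bf Wightman axioms for light scalar fields\\ in higher-dimensional conformal field theory}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{5mm}
\begin{center}
\textbf{\large Abstract}
\end{center}
Kravchuk, Qiao and Rychkov derived the Wightman axioms from the Euclidean axioms of conformal field theory for correlation functions of at most four points. We prove them for any number of points, for scalar fields of dimension $\Delta<\frac{d-1}{2}$ in dimension $d\geq3$. This range contains the order parameters of the three-dimensional Ising and $O(N)$ models. We assume reflection positivity, a convergent operator product expansion with discrete spectrum, and a power bound on each Euclidean correlation function separately. No uniformity in the number of points and no underlying measure is assumed. We show that the Osterwalder--Schrader linear growth condition then holds automatically.

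\tableofcontents

\begin{center}
\textbf{\large Introduction}
\end{center}

A conformal field theory is usually specified by its Euclidean correlation functions $S_n$ and then used in Minkowski space. The passage between the two is the Osterwalder--Schrader theorem \cite{OS1,OS2}. Besides covariance, symmetry, reflection positivity and clustering, this theorem requires the \emph{linear growth condition}
\begin{equation}\label{eq_growth}
|S_n(f)|\leq C\,(n!)^L\,|f|_{Ln},\qquad
|f|_N=\sup_{x,\ |\alpha|\leq N}(1+|x|^2)^{N/2}|\partial^\alpha f(x)|,
\end{equation}
where $C$ and $L$ do not depend on $n$, and $f$ is any Schwartz function vanishing to infinite order at coincident points. This condition concerns all $n$ at once, whereas each axiom of the conformal bootstrap concerns finitely many points.

Kravchuk, Qiao and Rychkov \cite{KQR} raised the problem of deriving the Wightman axioms from the Euclidean axioms of conformal field theory, with the three-dimensional Ising model as the leading example. They saw no way to verify \eqref{eq_growth}, and they treated scalar four-point functions by a direct analytic continuation. For more points, the results known to us use additional structure. In chiral theories the correlation functions are rational \cite{RTT}. For unitary full vertex operator algebras, \eqref{eq_growth} is proved in \cite{AMT} under hypotheses which include polynomial energy bounds. For scaling limits of Ising ferromagnets, the growth is controlled by a correlation inequality on the lattice \cite{Newman}.

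In this paper we solve the problem for light scalar fields. Suppose that $d\geq3$ and that the $S_n$ are conformally covariant, are reflection positive, and have a convergent operator product expansion with discrete spectrum. Suppose also that each $S_n$ has at most power singularities. We prove (Theorem \ref{thm_main}):
\begin{quote}
\emph{The correlation functions of scalar fields of dimension $\Delta<\frac{d-1}{2}$ satisfy \eqref{eq_growth}. Hence they are the Schwinger functions of Wightman fields.}
\end{quote}
For $d=3$ the condition reads $\Delta<1$. The numerical values for the order parameters of the Ising, $O(2)$ and $O(3)$ models are all close to $0.52$ \cite{KPSV}.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c|c}
\hline
 & \cite{KQR} & \cite{AMT} & this paper\\ \hline
dimension & $d\geq2$ & $d=2$ & $d\geq3$\\
number of points & $n\leq4$ & all $n$ & all $n$\\
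fields & scalars & quasi-primaries & scalars, $\Delta<\frac{d-1}{2}$\\
energy bounds assumed & no & yes & no\\ \hline
\end{tabular}
\end{table}

The proof has four steps.

\step{Dilation expansion}
We start from the idea behind the strong cluster decomposition of Moriwaki \cite{Moriwaki}. When a group of points is scaled by $t$, a correlation function becomes a convergent series $\sum c_\delta t^\delta$, and only finitely many exponents lie below any bound. We turn this finiteness into a linear recurrence between scales. It improves an arbitrary power bound to the nearest neighbour bound studied by Abdesselam \cite{Abdesselam}, up to a logarithm. Scaling limits were used earlier to isolate fields in \cite{FJ}.

\step{Sharp-time fields}
If $\Delta<\frac{d-1}{2}$, this bound allows us to restrict the field to a hyperplane. Reflection positivity then gives a positive functional on a commutative algebra, and so a scale of norms $\|\cdot\|_m$. We do not know that this functional comes from a measure, and we use only polynomials.

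\step{Locality}
This is the main step. We cut a smeared field into small cells and colour the cells at random with two colours. The two halves are close in norm, but by locality their powers are orthogonal for a positive form which measures energy. These powers therefore have small energy and are close to the vacuum. The resulting inequality bounds the $m$-th moment in terms of itself at a smaller scale, and scale covariance closes the estimate. Locality and positivity of the energy were combined in a similar spirit by Buchholz \cite{Buchholz} for bounded operators. The passage from a Poincar\'e inequality to moments follows \cite{AS}, and the iteration of square functions is familiar from Rosenthal's inequality \cite{Rosenthal}.

\step{Wedges}
The chessboard estimate \cite{FILS}, iterated as in the proof of the Golden--Thompson inequality \cite{Thompson}, bounds general correlation functions by sharp-time moments.

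\smallskip
The result has two limitations. First, we say nothing about fields with $\Delta\geq\frac{d-1}{2}$, even when they occur in products of light fields. Second, the power bound for each fixed $n$ is assumed and is not derived from the operator product expansion. It is one of the Osterwalder--Schrader axioms in \cite[Section 2.2]{KQR}, and it is necessary, since Schwinger functions of Wightman fields satisfy it.

Section 1 states the axioms and the classical results that we use. Section 2 proves the short-distance bound and constructs the sharp-time fields. Section 3 proves the moment bound and the main theorem. Appendix A contains the routine passage to the norms $|f|_N$.

\section{Preliminary}

We fix $d\geq3$. In this section we introduce the systems of correlation functions to be studied and collect some tools. We write $\Conf_n$ for the space of $n$-tuples $x$ of distinct points of $\R^d$, and we set $s(x)=\min_{i\neq j}|x_i-x_j|$.

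\subsection{Unitary systems of correlation functions}

Fix finitely many symbols $\phi_a$ and numbers $\Delta_a>0$. A \emph{monomial} is a commutative product $\phi_{a_1}(x_1)\cdots\phi_{a_n}(x_n)$ with $n\geq0$ and $x\in\Conf_n$. A \emph{cluster} is a finite sum of integrals of monomials against compactly supported complex measures on the spaces $\Conf_n$. Its support is the compact set of points of $\R^d$ which occur in it. Clusters with disjoint supports can be multiplied.

A M\"obius transformation $g$ acts on clusters whose support avoids $g^{-1}(\infty)$ by
\[
\phi_a(x)\longmapsto|g'(x)|^{\Delta_a}\phi_a(gx),
\]
where $|g'|$ is the conformal factor. The action is linear if $g$ preserves orientation, and antilinear otherwise. We write $t^D$ for the action of $x\mapsto tx$. A \emph{ball} is a M\"obius image of the open unit ball $\B$; in particular a half-space is a ball. The reflection in the boundary of a ball $U$ is denoted by $\Theta_U$.

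\begin{dfn}\label{def_system}
A \textbf{unitary system} assigns to each monomial a complex number $S(\phi_{a_1}(x_1)\cdots\phi_{a_n}(x_n))$, depending continuously on $x$, with $S(1)=1$. We extend $S$ to clusters by integration and require the following.
\begin{enumerate}
\item[(S1)] $S(gA)=S(A)$ for every orientation-preserving $g$.
\item[(S2)] $S(\Theta_UA\cdot A)\geq0$ if $A$ is supported in a half-space $U$.
\item[(S3)] There is a sequence $0=\delta_0<\delta_1<\cdots\to\infty$, with set of values $\Sigma$, such that for all monomials $A$ supported in $\B$ and $B$ supported outside $\overline\B$,
\[
S(B\cdot t^DA)=\sum_{\delta\in\Sigma}c_\delta(B,A)\,t^\delta\qquad(0<t\leq1).
\]
The series converges absolutely, and $c_0(B,A)=S(B)S(A)$.
\item[(S4)] For each $n$ there are $C_n,p_n$ such that
\[
|S(\phi_{a_1}(x_1)\cdots\phi_{a_n}(x_n))|\leq C_n\bigl(1+s(x)^{-1}+\max_i|x_i|\bigr)^{p_n}.
\]
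\end{enumerate}
\end{dfn}

The numbers $C_n$ and $p_n$ may grow arbitrarily fast.

\begin{rem}
Condition \textup{(S3)} is the operator product expansion. Consider a $d$-CC system in the sense of \cite{Moriwaki} with non-negative spectrum, whose degree zero part is spanned by the vacuum, and whose vacuum functional is invariant. The vacuum expectation values of its scalar primaries satisfy \textup{(S1)} and \textup{(S3)}. The coefficient $c_\delta$ is the term of degree $\delta$ in the strong cluster decomposition.
\end{rem}

Applying (S2) to $A+c$ with $c\in\mathbb{C}$ gives $S(\Theta_UA)=\overline{S(A)}$. Hence $S(gA)=\overline{S(A)}$ for every orientation-reversing $g$. By (S1), condition (S2) holds for every ball. We set $\|A\|_U^2=S(\Theta_UA\cdot A)$ whenever $A$ is supported in $U$ and $\Theta_UA$ is defined. If $U'$ is the ball complementary to $U$, the Cauchy--Schwarz inequality gives
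\begin{equation}\label{eq_CS}
|S(A\cdot B)|\leq\|A\|_U\|B\|_{U'}.
\end{equation}

\begin{lem}\label{lem_spectral}
Let $A$ be a finite linear combination of monomials supported in $\B\setminus\{0\}$. There are numbers $c_\delta\geq0$, with $c_0=|S(A)|^2$, such that for all finite sums with $0<t_j\leq1$,
\[
\Bigl\|\sum_j\alpha_jt_j^DA\Bigr\|_\B^2=\sum_{\delta\in\Sigma}c_\delta\Bigl|\sum_j\alpha_jt_j^\delta\Bigr|^2.
\]
\end{lem}
\begin{proof}
By (S1), $S(\Theta_\B(u^DA)\cdot t^DA)=S(\Theta_\B A\cdot(tu)^DA)$. So (S3) gives the formula with an absolutely summable sequence $c_\delta$. Taking $t_j=2^{-j}$, we find that $\sum c_\delta|R(2^{-\delta})|^2\geq0$ for every polynomial $R$, and hence for every continuous function $R$ on $[0,1]$. Each point $2^{-\delta}$ is isolated from the others, so $c_\delta\geq0$.
\end{proof}

If $U,V$ are balls with $\overline U\subset V$, some M\"obius transformation $g$ maps $(U,V)$ to $(q\B,\B)$, for a unique $q=q(U,V)\in(0,1)$. If $U$ is a fixed Euclidean ball and $V$ is a half-space whose boundary recedes to infinity, then $q(U,V)\to0$.

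\begin{lem}\label{lem_gap}
If $A$ is supported in $U$, then
\[
\|A\|_V^2\leq|S(A)|^2+q(U,V)^{2\delta_1}\|A\|_U^2
\]
whenever both sides are defined.
\end{lem}
\begin{proof}
By continuity we may assume that $A$ is a finite combination of monomials which avoid $g^{-1}(0)$. Put $A'=q^{-D}gA$. Then $\|A\|_U=\|A'\|_\B$ and $\|A\|_V=\|q^DA'\|_\B$, and we apply Lemma \ref{lem_spectral} to $A'$.
\end{proof}

\subsection{Classical tools}

The first tool is the construction of the Hamiltonian in \cite{OS1}. It uses translation invariance, (S2) and (S4), and does not use \eqref{eq_growth}.

\begin{prop}\label{prop_semigroup}
Let $U$ be a half-space with inner unit normal $v$. Let $\cH_U$ be the Hilbert space defined by the form $\langle A,B\rangle=S(\Theta_UA\cdot B)$ on clusters supported in $U$. The translations by $tv$, $t\geq0$, induce a strongly continuous semigroup $e^{-tH_U}$ on $\cH_U$ with $H_U\geq0$.
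\end{prop}

An \emph{axis} is an affine subspace of codimension two. For even $p$, divide the space around an axis into $p$ open wedges of angle $2\pi/p$. The reflections in their walls generate a group of order $p$. If $A$ is supported in one wedge, let $N_p(A)\geq0$ be the $p$-th root of the value of $S$ on the product of the $p$ images of $A$. Rotation invariance and \eqref{eq_CS} are the hypotheses of the abstract chessboard estimate \cite[Theorem 4.1]{FILS}, which gives the following.

\begin{prop}\label{prop_chess}
If $A_j$ is supported in the $j$-th wedge, then $|S(A_1\cdots A_p)|\leq\prod_jN_p(A_j)$.
\end{prop}

The third tool is the flat tube theorem of Malgrange and Zerner \cite{Epstein}. We state it after the substitution $z_j=\sigma\tanh w_j$, which maps the strip $|\operatorname{Im}w_j|<\pi/4$ onto a disc. The polydisc below lies in the image of the tube $\sum|\operatorname{Im}w_j|<\pi/4$.

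\begin{prop}\label{prop_tube}
Let $h$ be continuous on $(-\sigma,\sigma)^k$. Suppose that in each variable, with the others real and fixed, $h$ extends holomorphically to the disc $|z|<\sigma$, and that all these extensions are bounded by $M$. Then $h$ extends holomorphically to the polydisc $\max|z_j|<\sigma/(2k)$, with the same bound.
\end{prop}

Finally, for any points $y_1,\dots,y_r$ of $\R^{d-1}$ or $\R^d$ there is a unit vector $e$ with
\begin{equation}\label{eq_direction}
|e\cdot(y_i-y_j)|\geq c\,r^{-2}|y_i-y_j|\qquad\text{for all }i,j,
\end{equation}
where $c>0$ depends only on $d$. Indeed, each pair excludes a fraction $O(c\,r^{-2})$ of the unit sphere.

\section{Restriction of correlation functions to hyperplanes}

In this section we fix one field $\phi=\phi_a$, of dimension $\Delta$, and write $S_n(x)=S(\phi(x_1)\cdots\phi(x_n))$. In Section \ref{sec_short} we use the dilation expansion to determine the strength of the singularities of $S_n$. In Section \ref{sec_sharp} we restrict $\phi$ to a hyperplane. Constants in this section may depend on $n$ in any way.

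\subsection{A short-distance bound}\label{sec_short}

For $n\geq2$, let $r_i(x)=\min_{j\neq i}|x_i-x_j|$.

\begin{prop}\label{prop_short}
For every $n\geq2$ and $\Delta'>\Delta$, the function $|S_n(x)|\prod_ir_i(x)^{\Delta'}$ is bounded on bounded subsets of $\Conf_n$.
\end{prop}
\begin{proof}
Set
\[
G(x)=|S_n(x)|\prod_ir_i(x)^\Delta,\qquad \Pi(x)=\prod_{i<j}\frac{|x_i-x_j|}{\diam x}.
\]
Both are invariant under translations and dilations. By compactness, $M(u)=\sup\{G(x):\Pi(x)\geq u\}$ is finite for $u>0$. This settles $n=2$. For $n\geq3$ we show that there are $\kappa,C>0$ such that
\begin{equation}\label{eq_M}
G(x)\leq C\bigl(1+M(u^{1-\kappa})\bigr)\qquad\text{whenever $u=\Pi(x)$ is small.}
\end{equation}
Iterating this $O(\log\log u^{-1})$ times bounds $M(u)$ by a power of $\log u^{-1}$. The proposition follows, because $\Pi(x)\geq(s(x)/\diam x)^{n^2}$.

Write $s=s(x)$, so that $u\leq s/\diam x\leq u^{1/n^2}$. Place the origin at the midpoint of a closest pair, and number the points so that
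\[
s/2=|x_1|=|x_2|\leq|x_3|\leq\cdots\leq|x_n|.
\]
Since $|x_n|\geq\frac12\diam x$, there is $k$ with $2\leq k<n$ and $|x_k|/|x_{k+1}|\leq u^{4\kappa}$, where $4\kappa=n^{-3}$. Rescale so that $|x_{k+1}|=2$. Choose the integer $T$ such that the points $z_i=2^Tx_i$, $i\leq k$, satisfy $\frac14<|z_k|\leq\frac12$. Then $2^{-T}\leq8u^{4\kappa}$. For $j\geq0$ put
\begin{gather*}
x^{(j)}=(2^{-j}z_1,\dots,2^{-j}z_k,x_{k+1},\dots,x_n),\\
Z=\prod_{i\leq k}\phi(z_i),\qquad Y=\prod_{i>k}\phi(x_i),\qquad v_j=S(Y\cdot2^{-jD}Z).
\end{gather*}
Thus $x^{(T)}=x$ and $v_j=2^{-jk\Delta}S_n(x^{(j)})$.

For $i\leq k$ we have $r_i(x^{(j)})=2^{-j}r_i(x^{(0)})$. Any distance involving a point with index $i>k$ changes by a factor of at most $2$ as $j$ varies. Hence $G(x^{(j)})$ is comparable to $w|v_j|$, where $w=\prod_ir_i(x^{(0)})^\Delta$. All distances between the points of $x^{(0)}$ and the origin lie between $cu$ and $C/u$, and these points stay away from the unit sphere. So (S4) gives
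\[
w\,\|Y\|_{\B'}\|Z\|_\B\leq u^{-p}
\]
for small $u$, where $p$ does not depend on $x$.

Choose $N\geq1$ with $\kappa N\geq p$, and let
\[
R(\xi)=\prod_{\delta\in\Sigma,\ \delta<N}(\xi-2^{-\delta})=\sum_{l=0}^JR_l\xi^l.
\]
We have $|R|\leq1$ on $[0,1]$. By \eqref{eq_CS} and Lemma \ref{lem_spectral},
\[
w\Bigl|\sum_lR_lv_{j+l}\Bigr|\leq w\,\|Y\|_{\B'}\,\bigl\|2^{-jD}R(2^{-D})Z\bigr\|_\B\leq2^{-jN}u^{-p}.
\]
This is a linear recurrence for $wv_j$ with a small inhomogeneous term. The roots of $R$ are simple and lie in $(0,1]$, so the powers of its companion matrix are bounded. Solving the recurrence forward from $T'=\lfloor T/2\rfloor$, we obtain
\[
G(x)\leq C\Bigl(\max_{T'\leq j<T'+J}G(x^{(j)})+2^{-T'N}u^{-p}\Bigr).
\]
For small $u$ we have $2^{-T'}\leq u^\kappa$, so the last term is at most $1$. For the indices $j$ in the maximum, $\Pi(x^{(j)})\geq c\,2^{T-j}u\geq u^{1-\kappa}$. This proves \eqref{eq_M}.
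\end{proof}

\subsection{Sharp-time fields}\label{sec_sharp}

From now on we assume that $\Delta<\frac{d-1}{2}$. We write points of $\R^d$ as $(t,y)\in\R\times\R^{d-1}$, and $e_0=(1,0)$.

\begin{lem}\label{lem_dominated}
Let $F$ be a bounded measurable function on $(\R^{d-1})^n$ with bounded support. Then
\[
\int F(y)\,S_n\bigl((t_1,y_1),\dots,(t_n,y_n)\bigr)\,dy
\]
converges absolutely, with an integrable majorant which is locally uniform in $t\in\R^n$. It is therefore continuous in $t$. The same holds if the $y_i$ lie in a half-hyperplane bounded by an axis, and $y_i$ is rotated about the axis by an angle $\theta_i$ instead of being translated.
\end{lem}
\begin{proof}
In both cases the moved points satisfy $|x_i-x_j|\geq|y_i-y_j|$. By Proposition \ref{prop_short}, the integrand is bounded by $C|F|\prod_ir_i(y)^{-\Delta'}$, where we choose $\Delta'$ with $2\Delta<2\Delta'<d-1$. For almost every $y$, the edges joining each point to its nearest neighbour form a forest, and each edge occurs at most twice in this product. On bounded sets the product is therefore at most a constant times the sum over forests of $\prod_{\{i,j\}}|y_i-y_j|^{-2\Delta'}$. Integrating over leaves successively shows that each term is finite.
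\end{proof}

Let $\cP$ be the real commutative algebra of finite sums
\[
P=\sum_n\int F_n(y)\,\phi(0,y_1)\cdots\phi(0,y_n)\,dy,
\]
where the kernels $F_n$ are real, bounded, measurable and of bounded support. We write $\phi(g)=\int g(y)\phi(0,y)dy$. By Lemma \ref{lem_dominated}, integration against $S_n$ defines a linear functional $\E$ on $\cP$. It is real, because the reflection in the hyperplane fixes each point of the hyperplane.

Let $P_\epsilon$ be obtained by restricting the kernels to $s(y)\geq\epsilon$. It is both an element of $\cP$ and a cluster. Let $P_\epsilon(t)$ be its translate by $te_0$. Let $\cH$ and $H$ be given by Proposition \ref{prop_semigroup} for the half-space $t>0$. By Lemma \ref{lem_dominated},
\[
\langle P_\epsilon(t),Q_{\epsilon'}(t')\rangle\longrightarrow\E[PQ]\qquad(\epsilon,\epsilon',t,t'\downarrow0).
\]
Hence $P_\epsilon(t)$ converges to a vector of $\cH$, which we again denote by $P$. We have $P_\epsilon\to P$ in $\cH$, and
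\begin{equation}\label{eq_vectors}
\langle P,Q\rangle=\E[PQ],\qquad
\langle P_\epsilon,e^{-tH}Q_\epsilon\rangle=S\bigl(P_\epsilon\cdot Q_\epsilon(t)\bigr)\quad(t>0).
\end{equation}
In particular $\E[P^2]\geq0$. For $m\in\{2,4,8,\dots\}$ we set $\|P\|_m=\E[P^m]^{1/m}$. Only these exponents will be used.

\begin{lem}\label{lem_holder}
We have $|\E[P_1\cdots P_m]|\leq\prod_i\|P_i\|_m$. Each $\|\cdot\|_m$ is a seminorm, and $\|\cdot\|_m\leq\|\cdot\|_{2m}$. For any finite family $B_i\in\cP$ there are signs $\varepsilon_i$ with
\begin{equation}\label{eq_khintchine}
\Bigl\|\sum_i\varepsilon_iB_i\Bigr\|_{2m}\leq\sqrt{2m}\,\Bigl\|\sum_iB_i^2\Bigr\|_m^{1/2}.
\end{equation}
\end{lem}
\begin{proof}
By the Cauchy--Schwarz inequality,
\[
\E[P_1\cdots P_m]^2\leq\E[P_1^2\cdots P_{m/2}^2]\;\E[P_{m/2+1}^2\cdots P_m^2].
\]
The first assertion follows by induction on $m$. Expanding $(P+Q)^m$ gives the triangle inequality, and taking half of the factors equal to $1$ gives monotonicity.

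The average of $\E[(\sum\varepsilon_iB_i)^{2m}]$ over all signs is $\sum_{|\alpha|=m}\frac{(2m)!}{(2\alpha)!}\E[B^{2\alpha}]$. Each $\E[B^{2\alpha}]$ is non-negative, and $(2\alpha)!\geq2^m\alpha!$. So the average is at most $\frac{(2m)!}{2^mm!}\E[(\sum B_i^2)^m]$. Since $\frac{(2m)!}{2^mm!}\leq(2m)^m$, this gives \eqref{eq_khintchine}.
\end{proof}

\section{Construction of Wightman fields}

In this section we control the dependence on the number of points. Section \ref{sec_form} introduces a positive quadratic form on $\cP$ and proves that it is local. Section \ref{sec_moments} uses this form to bound the sharp-time moments. Section \ref{sec_wedges} deduces the main theorem. From now on, constants $C$ and $c$ do not depend on the number of points, on the exponent $m$, or on the scales $\ell$ and $\rho$.

\subsection{A local energy form}\label{sec_form}

The sine integral $\Si(u)=\int_0^u\frac{\sin\tau}{\tau}d\tau$ satisfies $\frac12\min(u,1)\leq\Si(u)\leq2$ for $u\geq0$. For $0<\rho\leq1$ we define a symmetric bilinear form on $\cP$ by
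\[
\mathcal{E}_\rho(P,Q)=\operatorname{Re}\langle P,\Si(\rho H)Q\rangle.
\]
Then $0\leq\mathcal{E}_\rho(P,P)\leq2\|P\|_2^2$. Let $I=[0,1]^{d-1}$.

\begin{lem}\label{lem_poincare}
If $P\in\cP$ is supported in $I$, then
\[
\|P\|_2^2\leq2\,\E[P]^2+C\rho^{-1}\mathcal{E}_\rho(P,P).
\]
\end{lem}
\begin{proof}
We may replace $P$ by $P_\epsilon$. Fix a Euclidean ball $U\supset I$ whose centre lies in the hyperplane $t=0$ but outside $I$. The inversion $\Theta_U$ preserves this hyperplane. So $\Theta_UP\in\cP$, and $\|\Theta_UP\|_2=\|P\|_2$ by covariance. Therefore
\[
\|P\|_U^2=\E[\Theta_UP\cdot P]\leq\|P\|_2^2.
\]
Fix $t_0\geq1$ so large that $V=\{t<t_0/2\}$ satisfies $q(U,V)^{2\delta_1}\leq\frac12$. By \eqref{eq_vectors} and Lemma \ref{lem_gap},
\[
\langle P,e^{-t_0H}P\rangle=\|P\|_V^2\leq\E[P]^2+\tfrac12\|P\|_2^2.
\]
Thus $\frac12\|P\|_2^2\leq\E[P]^2+\langle P,(1-e^{-t_0H})P\rangle$. It remains to note that $1-e^{-t_0E}\leq2t_0\rho^{-1}\Si(\rho E)$ for all $E\geq0$.
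\end{proof}

The next lemma is local commutativity at short times. It has to be proved from the Euclidean axioms, since Wightman fields are not yet available. Let $0<\ell\leq1$. We call a family of cubes of side $\ell$ in $\R^{d-1}$ \emph{$m$-sparse} if their centres are at mutual distance at least $C_0m^2\ell$. By \eqref{eq_direction}, we can fix an integer $C_0=C_0(d)$ with the following property: any $m$ or fewer cubes of such a family have projections to some line which are separated by gaps of length at least $2\ell$.

\begin{lem}\label{lem_local}
Let $K_1,\dots,K_r$, with $r\leq m$, be distinct cubes of an $m$-sparse family. Let $P$ be supported in the union of some of them, and $Q$ in the union of the others. Then $\mathcal{E}_\rho(P,Q)=0$ for $\rho=\ell/(16m^2)$.
\end{lem}
\begin{proof}
We may replace $P,Q$ by $P_\epsilon,Q_\epsilon$. Choose a unit vector $e\in\R^{d-1}$ along a line as above. Number the cubes in the order of their projections, and let $b_j$ be the midpoint of the $j$-th gap. Put $v_\pm=(e\pm e_0)/\sqrt2$. Each of the two hyperplanes
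\[
L_j^\pm=\{x\in\R^d:v_\pm\cdot x=b_j/\sqrt2\}
\]
separates $K_1,\dots,K_j$ from $K_{j+1},\dots,K_r$, and has distance at least $\ell/\sqrt2$ from all of them.

Let $\sigma=\ell/(4m)$. Take a monomial occurring in $P\cdot Q$. For real parameters $|z_j^\pm|\leq\sigma$, translate its points in $K_i$ by $\sum_{j<i}(z_j^+v_++z_j^-v_-)$, and let $h(z)$ be the value of $S$ on the result. No point moves by more than $\ell/2$, so none crosses any $L_j^\pm$.

The variable $z_j^\pm$ translates all points on one side of $L_j^\pm$ along the normal. By Proposition \ref{prop_semigroup}, as a function of this variable alone,
\[
h=\langle\Psi,e^{-(z_j^\pm+\sigma)H_U}\Psi'\rangle,
\]
where $U$ is that side. This is holomorphic for $|z_j^\pm|<\sigma$ and bounded there by $\|\Psi\|\|\Psi'\|$. By compactness the bound is uniform in the other variables and in the monomial. There are fewer than $2m$ variables. So by Proposition \ref{prop_tube}, $h$ is holomorphic and uniformly bounded on the polydisc of radius $\sigma/(4m)=\rho$.

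Put $\chi_i=0$ for the cubes of $P$ and $\chi_i=1$ for those of $Q$. The choice $z_j^\pm=\pm(\chi_{j+1}-\chi_j)t/\sqrt2$ translates $K_i$ by $(\chi_i-\chi_1)te_0$. Integrating over the monomials, we see that $f(t)=S(P\cdot Q(t))$ extends holomorphically to the disc $|t|<\sqrt2\rho$. By \eqref{eq_vectors},
\[
f(t)=\langle P,e^{-tH}Q\rangle\quad(t>0),\qquad f(t)=\langle Q,e^{tH}P\rangle\quad(t<0).
\]
These identities extend to the two half-discs, and by continuity to the imaginary axis. Hence
\[
\langle P,e^{i\tau H}Q\rangle=\langle Q,e^{-i\tau H}P\rangle=\overline{\langle P,e^{i\tau H}Q\rangle}\qquad(-\rho\leq\tau\leq\rho).
\]
It follows that $\operatorname{Re}\langle P,\sin(\tau H)Q\rangle=0$ for these $\tau$. Integrate against $d\tau/\tau$ over $[\eta,\rho]$ and let $\eta\downarrow0$. Since $\Si(\eta H)\to0$ strongly, we get $\mathcal{E}_\rho(P,Q)=0$.
\end{proof}

\subsection{Growth of the sharp-time moments}\label{sec_moments}

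\begin{prop}\label{prop_rosenthal}
Let $K$ run over an $m$-sparse family of cubes of side $\ell$ in $I$, and let $B_K\in\cP$ be supported in $K$. For every power of two $m'$ with $4\leq m'\leq m$,
\[
\Bigl\|\sum_KB_K\Bigr\|_{m'}\leq2\Bigl\|\sum_KB_K\Bigr\|_2+Cm^{5/2}\ell^{-1/2}\Bigl\|\sum_KB_K^2\Bigr\|_{m'/2}^{1/2}.
\]
\end{prop}
\begin{proof}
Put $B=\sum B_K$ and $\rho=\ell/(16m^2)$. Let $k$ be a power of two with $2\leq k\leq m'/2$. By \eqref{eq_khintchine}, we can choose signs such that
\[
\eta:=\Bigl\|\sum_K\varepsilon_KB_K\Bigr\|_{2k}\leq\sqrt{2k}\,\Bigl\|\sum_KB_K^2\Bigr\|_{m'/2}^{1/2}.
\]
Set
\[
B_\pm=B\pm\sum_K\varepsilon_KB_K=2\sum_{\varepsilon_K=\pm1}B_K.
\]
Reversing all signs if necessary, we assume that $b:=\|B_+\|_{2k}\geq\|B_-\|_{2k}$. Then $\|B\|_{2k}\leq b$.

Let $P=B_+^k$ and $Q=B_-^k$. Each term of $P$ involves at most $k$ cubes of sign $+1$, and each term of $Q$ at most $k$ cubes of sign $-1$. So $\mathcal{E}_\rho(P,Q)=0$ by Lemma \ref{lem_local}, and
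\[
\mathcal{E}_\rho(P,P)\leq\mathcal{E}_\rho(P,P)+\mathcal{E}_\rho(Q,Q)=\mathcal{E}_\rho(P-Q,P-Q)\leq2\|P-Q\|_2^2.
\]
Since $P-Q=(B_+-B_-)\sum_{i<k}B_+^iB_-^{k-1-i}$, Lemma \ref{lem_holder} gives $\|P-Q\|_2\leq2k\eta\,b^{k-1}$. Now Lemma \ref{lem_poincare} yields
\[
b^{2k}\leq2\|B_+\|_k^{2k}+C\rho^{-1}k^2\eta^2\,b^{2k-2}.
\]
One of the two terms on the right is at least $b^{2k}/2$. Hence either $b\leq2^{1/k}\|B_+\|_k$ or $b\leq Ck\rho^{-1/2}\eta$. Moreover $\|B_+\|_k\leq\|B\|_k+\eta$. In both cases,
\[
\|B\|_{2k}\leq2^{1/k}\|B\|_k+Ck^{3/2}m\,\ell^{-1/2}\Bigl\|\sum_KB_K^2\Bigr\|_{m'/2}^{1/2}.
\]
We apply this for $k=2,4,\dots,m'/2$. The product of the factors $2^{1/k}$ is at most $2$, and the assertion follows.
\end{proof}

Set
\[
\lambda_m=\sup\bigl\{\|\phi(g)\|_m:\ g\text{ real},\ |g|\leq1_I\bigr\}.
\]
This number is finite by Lemma \ref{lem_dominated}. Its finiteness is what allows us to absorb a term in the next proof.

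\begin{thm}\label{thm_moments}
There are $C$ and $L_0$ such that $\lambda_m\leq Cm^{L_0}$ for all $m$.
\end{thm}
\begin{proof}
Since $d\geq3$, we have $\Delta<\frac{d-1}{2}\leq d-2$. Fix $J\geq1$ with
\[
\gamma:=d-2-\Delta-(d-1)2^{-J}>0.
\]
Let $m\geq2^{J+1}$, let $1/\ell$ be a positive integer, and let $|g|\leq1_I$. Divide $I$ into $\ell^{1-d}$ cubes $K$ of side $\ell$, and put $B_K=\phi(g1_K)$. By translation and dilation covariance,
\begin{equation}\label{eq_scaling}
\|B_K\|_{m'}\leq\ell^{d-1-\Delta}\lambda_{m'}\qquad\text{for every }m'.
\end{equation}
The cubes split into at most $(C_0m^2)^{d-1}$ families, each of them $m$-sparse. Fix one family, and for $0\leq j\leq J$ set
\[
\nu_j=\Bigl\|\sum_KB_K^{2^j}\Bigr\|_{m/2^j}^{2^{-j}},
\]
where the sum is over this family.

Apply Proposition \ref{prop_rosenthal} to the elements $B_K^{2^j}$ with $m'=m/2^j$, and take the $2^j$-th root. We bound the first term by the triangle inequality and \eqref{eq_scaling}. With $\Gamma=Cm^5/\ell\geq1$, this gives
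\[
\nu_j\leq2\ell^{1-d}\lambda_{2^J}+\Gamma^{2^{-j-1}}\nu_{j+1}\qquad(j<J).
\]
The triangle inequality and \eqref{eq_scaling} also give
\[
\nu_J\leq\ell^{(1-d)2^{-J}}\ell^{d-1-\Delta}\lambda_m=\ell^{1+\gamma}\lambda_m.
\]
The product of the factors $\Gamma^{2^{-j-1}}$ is at most $\Gamma$. Hence $\nu_0\leq\Gamma\,(2J\ell^{1-d}\lambda_{2^J}+\ell^{1+\gamma}\lambda_m)$. Summing over the families and taking the supremum over $g$, we obtain
\[
\lambda_m\leq C_1m^{2d+3}\bigl(\ell^{-d}\lambda_{2^J}+\ell^\gamma\lambda_m\bigr).
\]
Let $1/\ell$ be the least integer with $C_1m^{2d+3}\ell^\gamma\leq\frac12$. It is bounded by a polynomial in $m$. Absorbing the last term in the left-hand side proves the theorem.
\end{proof}

\begin{rem}
The constants depend only on $d$, $\Delta$, $\delta_1$ and $\lambda_{2^J}$. For $d=3$ and $\Delta<\frac34$ one may take $J=3$. In that case the eight-point function controls the growth of all the others.
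\end{rem}

\subsection{From moments to the Wightman axioms}\label{sec_wedges}

We return to the whole family $\phi_a$, and assume that $\Delta_a<\frac{d-1}{2}$ for all $a$. Fix an axis and a half-hyperplane bounded by it. Let $g$ be a real bounded function with compact support in the open half-hyperplane. We write $\phi_a(g,\theta)$ for the image of $\phi_a(g)$ under the rotation by $\theta$ about the axis. By Euclidean invariance, the results above apply to this hyperplane.

\begin{lem}\label{lem_wedge}
Let $p\geq2$ be a power of two. If the angles $\theta_1,\dots,\theta_n\in\R/2\pi\mathbb{Z}$ are at mutual distance greater than $2\pi/p$, then
\[
\Bigl|S\Bigl(\prod_i\phi_{a_i}(g_i,\theta_i)\Bigr)\Bigr|\leq\prod_i\|\phi_{a_i}(g_i)\|_p.
\]
\end{lem}
\begin{proof}
Choose $p$ wedges whose walls avoid the angles $\theta_i$. Each wedge contains at most one factor, and $N_p(1)=1$. By Proposition \ref{prop_chess}, it is enough to prove for a single field that
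\[
N(\theta):=N_p(\phi(g,\theta))\leq\|\phi(g)\|_p\qquad(0<\theta<2\pi/p),
\]
where the walls are now at the multiples of $2\pi/p$.

The number $N(\theta)^p$ is the correlation function of $p$ copies of $\phi(g)$ at the angles $\pm\theta+4\pi j/p$. By Lemma \ref{lem_dominated}, $N$ extends continuously to $[0,2\pi/p]$. Apply Proposition \ref{prop_chess} to this configuration with the walls rotated by $\alpha$. If $0<\theta\pm\alpha<2\pi/p$, we get
\[
N(\theta)^2\leq N(\theta-\alpha)N(\theta+\alpha).
\]
So $N$ is convex, and it is bounded by its common value at the two endpoints.

For $k=1,2,4,\dots,p/2$, let
\[
Z_k=S\Bigl(\prod_{j=1}^k\phi(g,2\pi j/k)^{p/k}\Bigr),
\]
which is defined by Lemma \ref{lem_dominated}. Then $N(0)^p=Z_{p/2}$ and $Z_1=\|\phi(g)\|_p^p$.

Let $k\geq2$. Replace each power in $Z_k$ by $\prod_l\phi(g,2\pi j/k+\alpha_l)$, with small distinct $\alpha_l>0$. Apply Proposition \ref{prop_chess} with $k$ wedges whose walls are at the angles $2\pi j/k$. The images of one such group approach every second wall from both sides as $\alpha_l\to0$. In the limit we obtain $|Z_k|\leq Z_{k/2}$. Therefore $Z_{p/2}\leq Z_1$, as required.
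\end{proof}

We can now prove the main result.

\begin{thm}\label{thm_main}
Let $d\geq3$, and let $S$ be a unitary system with $\Delta_a<\frac{d-1}{2}$ for all $a$. Then its correlation functions satisfy the linear growth condition \eqref{eq_growth}. Consequently, there are Hermitian scalar fields on $d$-dimensional Minkowski space which satisfy all the Wightman axioms, and whose Schwinger functions are the given functions, for every number of points.
\end{thm}
\begin{proof}
Theorem \ref{thm_moments} and Lemma \ref{lem_wedge} imply \eqref{eq_growth}; the details are in Appendix A.

The theorem of Osterwalder and Schrader \cite{OS2} states that distributions which satisfy \eqref{eq_growth}, Euclidean invariance, reflection positivity, symmetry and the cluster property are the Schwinger functions of a Wightman theory. It is written there for one scalar field and $d=4$. Its proof applies equally to finitely many scalar fields and to other dimensions; see also the review in \cite{KQR}.

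Invariance and symmetry are part of Definition \ref{def_system}. Reflection positivity extends from clusters to Schwartz test functions by (S4) and dominated convergence.

For the cluster property, let $A,B$ be clusters, and let $B_y$ be the translate of $B$ by $y$. Apply \eqref{eq_CS} to $A-S(A)$ and $B_y$, using the hyperplane which bisects the segment from $0$ to $y$. By Lemma \ref{lem_gap}, the first norm tends to zero as $y\to\infty$ and the second stays bounded. Thus $S(A\cdot B_y)\to S(A)S(B)$. Spatial translations are unitary on $\cH$, so this limit extends by density to the test functions of \cite{OS2}.
\end{proof}

\appendix
\section{Estimates for test functions}

In this appendix we deduce \eqref{eq_growth} from Theorem \ref{thm_moments} and Lemma \ref{lem_wedge}. Here $S_n$ denotes any $n$-point function of the fields $\phi_a$, and $\lambda_p$ is the maximum of the corresponding numbers over $a$. Since $S_1=0$ by covariance, we take $n\geq2$. Let $\|f\|_*$ be the maximum of $\|\partial^\alpha f\|_\infty$ over the multi-indices whose $dn$ entries are all at most $2$.

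\begin{lem}\label{lem_app}
There are $C$ and $L_1$ with the following property. If $0<h\leq1$ and $f$ is smooth with support in $\{s(x)\geq h,\ \max|x_i|\leq2/h\}$, then
\[
|S_n(f)|\leq(Cn/h)^{L_1n}\|f\|_*.
\]
\end{lem}
\begin{proof}
Let $b=ch/n^2$, with $c$ small. Take a tensor product partition of unity subordinate to products $K_1\times\cdots\times K_n$ of cubes of side $b$ in $\R^d$. At most $(C/(hb))^{dn}$ of these products meet the support of $f$. Expand each piece of $f$ in a Fourier series on its product of cubes. The absolute values of the coefficients sum to at most $C^n\|f\|_*$. After separating real and imaginary parts, it is enough to bound $S_n(f_1\otimes\cdots\otimes f_n)$ for real $f_i$ with $|f_i|\leq1_{K_i}$.

By \eqref{eq_direction}, if $c$ is small there is a unit vector $e$ such that the projections of the $K_i$ to $\R e$ are separated by gaps of length at least $b$. Choose a unit vector $e'\perp e$, put $\Lambda=100/(h^2b)$, and take the axis $\{e\cdot x=0,\ e'\cdot x=-\Lambda\}$. The angle about this axis is given by $\tan\theta=e\cdot x/(e'\cdot x+\Lambda)$.

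On the cubes we have $|x|\leq3/h$, so $|\Lambda\tan\theta-e\cdot x|\leq b/5$ and $|\tan\theta|\leq1$. Hence points of different cubes have angles which differ by at least $b/(4\Lambda)$. Choose a power of two $p\leq C\Lambda/b$ with $2\pi/p<b/(4\Lambda)$.

In cylindrical coordinates,
\[
\int f_i(x)\phi_{a_i}(x)\,dx=\int\phi_{a_i}(g_{i,\theta},\theta)\,d\theta,
\]
where $|g_{i,\theta}|\leq2\Lambda$ and $g_{i,\theta}$ is supported in a unit cube. By Lemma \ref{lem_wedge} and Theorem \ref{thm_moments},
\[
|S_n(f_1\otimes\cdots\otimes f_n)|\leq(4\pi\Lambda\lambda_p)^n\leq(C\Lambda p^{L_0})^n.
\]
The numbers $\Lambda$, $p$ and $1/b$ are bounded by fixed powers of $Cn/h$, and the lemma follows.
\end{proof}

Let $\zeta_h$ be the convolution of the indicator function of $\{s(x)>2h,\ \max|x_i|<1/h\}$ with a product of $dn$ one-dimensional mollifiers, supported in $\max|x_i|\leq h/2$. Then $\zeta_h$ has support as in Lemma \ref{lem_app}, and $\|\zeta_h\|_*\leq(C/h)^{2dn}$.

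Let $f$ be a Schwartz function vanishing to infinite order at coincident points. Put $f_0=\zeta_1f$ and $f_j=(\zeta_{2^{-j}}-\zeta_{2^{1-j}})f$ for $j\geq1$. By (S4) and dominated convergence, $S_n(f)=\sum_jS_n(f_j)$.

For $j\geq1$, each point of the support of $f_j$ satisfies $s(x)\leq6\cdot2^{-j}$ or $\max|x_i|\geq2^{j-2}$. We use Taylor's formula of order $Mn$ at a coincident point in the first case, and the weight in the norm in the second. For any fixed positive integer $M$, this gives
\[
\|f_j\|_*\leq(C2^j)^{2dn}\,(C2^{-j})^{Mn}\,|f|_{(M+2d)n}.
\]
The same bound is clear for $j=0$. Take $M\geq L_1+2d+1$, apply Lemma \ref{lem_app} with $h=2^{-j}$, and sum over $j$. We obtain
\[
|S_n(f)|\leq(Cn)^{L_1n}\,|f|_{(M+2d)n},
\]
which implies \eqref{eq_growth}.

\end{document}
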